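# Hecke eigensheaves from conformal blocks at admissible level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abedin, Felder and Windesheim showed that pulling conformal blocks back to the Hecke stack amounts to inserting a twisted vacuum module. We compute the full Hecke functor, push-forward included, at every admissible level. The answer is an eigenproperty for the metaplectic dual group with principal Arthur parameter. We also show that the vacuum blocks are nonzero on every curve. We deduce that theta sheaves exist for every simply connected simple group, every metaplectic cover and every complex curve. This answers a question of Lysenko over $\mathbb C$.

## 1. Introduction

### 1.1. Setting

Let $G\supset B\supset T$ be a connected almost simple complex group with Weyl group $W$. Identify $\mathfrak h$ with $\mathfrak h^*$ by the invariant form for which long roots have square length $2$. Put $\mathcal O=\mathbb C[[t]]$.

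Let $X$ be a smooth connected projective complex curve with a theta characteristic $\vartheta$. Fix a nonempty finite set of points $z_i$ with formal coordinates, and let $X^\circ$ be its complement. Choose closed subgroups $K_i\subset G(\mathcal O)$, each containing a congruence subgroup. Let $Y$ be the stack of $G$-bundles with $K_i$-structures at the $z_i$.

Let $M_i$ be smooth $(\widehat{\mathfrak g},K_i)$-modules of level $k$, and put $M=\bigotimes M_i$. The sheaf of coinvariants $\Delta(M)$, whose dual is the sheaf of conformal blocks, is a $k$-twisted D-module on $Y$. Inserting a further module $N$ at a moving point gives $\Delta(M,N)$ on $Y\times X^\circ$, with the Sugawara connection along $X^\circ$. Write $V_k$ for the vacuum module and $L_k=V_k/J$ for its simple quotient.

Let $k+h^\vee=p/q$ in lowest terms, with $q\ge1$. Put $h_q=h^\vee$ if $q$ is prime to the lacing number. Otherwise let $h_q$ be the Coxeter number. The level is *admissible*, in the sense of Kac and Wakimoto, if $p\ge h_q$.

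For a root $\alpha$, let $q_\alpha$ be the denominator of $k(\alpha^\vee,\alpha^\vee)/2$. Put
$$\Lambda^\sharp=\{\lambda\in X_*(T):k\lambda\in X^*(T)\},\qquad Q^\sharp=\sum_\alpha\mathbb Z\,q_\alpha\alpha^\vee,\qquad \Omega=\Lambda^\sharp/Q^\sharp .$$
Let $H$ be the group with cocharacter lattice $\Lambda^\sharp$, coroots $q_\alpha\alpha^\vee$ and roots $\alpha/q_\alpha$. Its Langlands dual $H^\vee$ is the metaplectic dual group of [FL].

For dominant $\lambda\in\Lambda^\sharp$, let $V^\lambda_\bullet$ be the irreducible representation of $H^\vee$ of highest weight $\lambda$. We regard it as a complex by placing the weight $\mu$ in degree $\langle2\rho_H,\mu\rangle$. This is the grading given by a principal $SL_2$.

The orbit $\mathrm{Gr}^\lambda$ carries an equivariant $k$-twisted rank one local system exactly when $\lambda\in\Lambda^\sharp$ [FL, §2.1]. Let $\mathrm{IC}^\lambda$ and $j^\lambda_*$ be its intermediate and $*$-extensions, perversely normalized. They define Hecke functors from $Y$ to $Y\times X^\circ$:
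$$\mathsf H^\lambda(F)=\mathrm{IC}^\lambda*(F\boxtimes\mathcal O_{X^\circ}),\qquad \mathsf H^\lambda_\circ(F)=j^\lambda_**(F\boxtimes\mathcal O_{X^\circ}).$$

### 1.2. Previously known results

* The main theorem of [AFW] identifies the pull-back of $\Delta(M)$ to the open Hecke stratum of type $\lambda$ with the insertion of the twisted vacuum module $V_k^{t^\lambda}$. The push-forward of this pull-back is $\mathsf H^\lambda_\circ\Delta(M)$. It is not computed there.
* Beilinson and Drinfeld [BD] showed that derived localization commutes with convolution, and proved the eigenproperty at the critical level. At integral level the constant sheaf is an eigensheaf with eigenvalue $V^\lambda_\bullet$.
* Eigensheaves with this eigenvalue for a nontrivial twisting are called *theta sheaves*. Lysenko constructed them for the double cover of $Sp_{2n}$ on any curve [Ly1], and for all covers of $SL_2$ on $\mathbb P^1$ [Ly2]. Working with simply connected simple groups, he asked whether they exist for all $G$ and all $X$ [Ly2, §2, problem 1]. I know of no general answer.
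* Dhillon [D] showed that integral intertwining functors act on dominant highest weight modules by cohomological shifts. This local observation is the model for Sections 3 and 4.
* At admissible level, holonomicity of blocks in genus one is proved in [AvEL], and local freeness in genus zero in [AL].

### 1.3. New results

Identify $\Omega$ with the group of length zero elements in the extended affine Weyl group $W\ltimes\Lambda^\sharp$ of $H$. For $\omega\in\Omega$, let $L_\omega$ be the simple $\widehat{\mathfrak g}$-module of highest weight $\omega\cdot k\Lambda_0$ (dot action). It is $L_k$ if $\omega=1$. Otherwise its finite highest weight is $(p-h_q)\varpi_j$, where $j$ is the image of the affine node under $\omega$.

**Theorem A.** *Let $k$ be admissible, and suppose that at least one $M_i$ is an $L_k$-module. Let $\lambda\in\Lambda^\sharp$ be dominant, with class $\omega\in\Omega$ and associated parabolic subgroup $P_\lambda$. In the derived category of twisted D-modules on $Y\times X^\circ$,*
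$$\mathsf H^\lambda\Delta(M)\cong\Delta(M,L_\omega)\otimes V^\lambda_\bullet,$$
$$\mathsf H^\lambda_\circ\Delta(M)\cong\Delta(M,L_\omega)\otimes H^\bullet(G/P_\lambda)[\langle2\rho_H,\lambda\rangle].$$
*If $\lambda\in Q^\sharp$ or $p=h_q$, then $\Delta(M,L_\omega)\cong\Delta(M)\boxtimes\mathcal O_{X^\circ}$.*

For example, let $G=SL_2$, $q$ odd and $\lambda=q\alpha^\vee$. Integration over a Schubert variety of dimension $2q$ then tensors $\Delta(M)$ with $\mathbb C[2]\oplus\mathbb C\oplus\mathbb C[-2]$.

**Theorem B.** *For every admissible $k$ and every $X$, the twisted D-module $\Delta(L_k)$ on $\mathrm{Bun}_G$ is nonzero. It is holonomic with nilpotent singular support.*

Holonomicity follows readily from a theorem of Arakawa. The substance of Theorem B is the nonvanishing.

**Theorem C.** *Let $G$ be simply connected, $X$ arbitrary and $k\in\mathbb Q$. There is a nonzero semisimple $k$-twisted perverse sheaf $\Theta$ on $\mathrm{Bun}_G$, with nilpotent singular support, such that*
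$$\mathsf H^\lambda\Theta\cong(\Theta\boxtimes\mathbb C_X[1])\otimes V^\lambda_\bullet$$
*on $\mathrm{Bun}_G\times X$ for all dominant $\lambda\in\Lambda^\sharp$.*

The Hecke property proved here is the existence of these isomorphisms for all $\lambda$. I do not construct coherence data for tensor products and fusion. Theorem C uses the classical topology, and makes no claim in positive characteristic.

## 2. Twisted Hecke functors

### 2.1. Spaces

Let $\widehat G$ be the central extension of $G(\!(t)\!)$ defined by the determinant line of the adjoint representation. Let $\mathsf A$ be the connected double cover of the group of coordinate changes fixing the origin. Put
$$\mathcal G=\widehat G\rtimes\mathsf A\ \supset\ \mathcal G^+=(G(\mathcal O)\times\mathbb G_m)\rtimes\mathsf A\ \supset\ \mathcal I,$$
where $\mathcal I$ is the preimage of $B$. Let $\mathcal Y$ classify:

* a point of $Y$, with underlying bundle $P$, and a nonzero vector of $\det R\Gamma(X,\mathfrak g_P)$;
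* a point $x\in X^\circ$, with a formal coordinate and a square root of its differential in $\vartheta$;
* a trivialization of $P$ on the formal disc at $x$.

The group $\mathcal G$ acts on $\mathcal Y$ on the right by regluing. So does the Lie algebra $\widetilde{\mathfrak g}=\widehat{\mathfrak g}\rtimes\mathcal O\partial_t$, in which $\partial_t$ moves $x$. We have $\mathcal Y/\mathcal G^+=Y\times X^\circ$, and $\mathcal Y/\mathcal I$ is a $G/B$-bundle over it.

Every sheaf on $\mathcal Y$ used below comes from a quotient by a congruence subgroup. These quotients are smooth algebraic stacks locally of finite type. Smooth pull-backs are normalized to be t-exact.

The maximal torus $\widehat T$ of $\mathcal I$ has character lattice
$$\widehat P=X^*(T)\oplus\mathbb Z\,2h^\vee\Lambda_0\oplus\mathbb Z\,\delta/2 .$$
For $\chi\in\widehat P_{\mathbb Q}/\widehat P$, let $D_\chi$ be the derived category of $(\mathcal I,\chi)$-equivariant D-modules on $\mathcal Y$. Let $\chi_0$ be the class of $k\Lambda_0$. A $k$-twisted complex $F$ on $Y\times X^\circ$ pulls back to an object $F_I\in D_{\chi_0}$.

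### 2.2. Standard facts

Let $w\in\widetilde W=W\ltimes X_*(T)$. The equivariant rank one local system on $\mathcal Iw\mathcal I$ has perverse extensions $j_{w!}$, $\mathrm{IC}_w$ and $j_{w*}$. They give functors $D_\chi\to D_{w\chi}$ by
$$(A*F)(y)=\int_{\mathcal G/\mathcal I}A(g)F(yg).$$
A real affine root $\beta$ is *$\chi$-integral* if $\langle\chi,\beta^\vee\rangle\in\mathbb Z$. We use the following standard facts; see [LY, D, DLYZ].

**(H1)** If $\ell(ww')=\ell(w)+\ell(w')$, then $j_{w*}*j_{w'*}\cong j_{ww'*}$. The same holds for $j_!$.

**(H2)** If the simple root $\alpha_s$ is not integral, then $j_{s!}=\mathrm{IC}_s=j_{s*}$, and $j_{s*}*j_{s*}$ is the unit.

**(H3)** If $\alpha_s$ is integral, the twisting descends along the $\mathbb P^1$-bundle $\pi_s$ given by the corresponding minimal parahoric. There is a triangle $\pi_s^*\pi_{s*}F[1]\to j_{s*}*F\to F$.

In case (H3), an object $F$ of the heart satisfies
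$$j_{s*}*F\cong F[1]\iff F\text{ is a pull-back along }\pi_s. \tag{1}$$
Indeed, the left side and the triangle identify $F$ with a cohomology object of $\pi_s^*\pi_{s*}F$. The converse holds because $H^\bullet(\mathbb A^1)=\mathbb C$.

In case (H2), convolution with $j_{s*}$ is right t-exact, being an affine push-forward. Its inverse has the same form, so it is t-exact.

Call $w$ *minimal* for $\chi$ if it sends positive $\chi$-integral roots to positive roots. A reduced expression of such a $w$ consists of steps of type (H2) and a length zero element. Hence
$$R_w:=j_{w*}*(-)$$
is a t-exact equivalence. By (H1) and (H2), it sends $j_{y!},\mathrm{IC}_y,j_{y*}$ to $j_{wy!},\mathrm{IC}_{wy},j_{wy*}$.

### 2.3. The integral Weyl group

The $\chi_0$-integral roots are the $\alpha+n\delta$ with $q_\alpha\mid n$. Up to scaling, these are the affine roots of $H$. The stabilizer of $\chi_0$ in $\widetilde W$ is
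$$W\ltimes\Lambda^\sharp=\Omega\ltimes W^\sharp,\qquad W^\sharp=W\ltimes Q^\sharp .$$
Write $S^\sharp$ for the simple reflections of $W^\sharp$ and $\ell^\sharp$ for its length function. The elements of $\Omega$ are minimal.

The simple integral roots are the finite simple roots $\alpha_i$ and one further root $\beta_0$. We have $\beta_0^\vee=qK-\theta^\vee$. Here $\theta$ is the highest root if $q$ is prime to the lacing number, and the highest short root otherwise. Thus
$$\langle k\Lambda_0+\widehat\rho,\alpha_i^\vee\rangle=1,\qquad\langle k\Lambda_0+\widehat\rho,\beta_0^\vee\rangle=p-h_q+1. \tag{2}$$
Since $\Omega$ permutes these roots, (2) gives the highest weight of $L_\omega$ stated in §1.3.

**Lemma 1.** *Let $r\in S^\sharp$ have root $\beta$. There are a minimal $w$ and a simple root $\alpha_s$ with $w\beta=\alpha_s$. Moreover,*
$$j_{r*}\cong j_{w^{-1}*}*j_{s*}*j_{w*},$$
*and $j_{r*}*j_{y*}\cong j_{ry*}$ whenever $y\in W\ltimes\Lambda^\sharp$ and $\ell^\sharp(ry)>\ell^\sharp(y)$.*

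*Proof.* If $\beta$ is not simple, choose a simple affine root $\alpha$ with $\langle\beta,\alpha^\vee\rangle>0$. It is not integral, because distinct simple integral roots pair nonpositively. So $s_\alpha\beta$ is a simple integral root for $s_\alpha\chi_0$, of smaller height. Iterating produces $w$.

If $\ell^\sharp(ry)>\ell^\sharp(y)$, then $(wy)^{-1}\alpha_s=y^{-1}\beta>0$. Hence
$$R_{w^{-1}}(j_{s*}*R_wj_{y*})=R_{w^{-1}}j_{swy*}=j_{ry*}.$$
The case $y=1$ gives the first formula, and the second follows. ∎

### 2.4. Stalks

Consider $k$-twisted, $(\mathcal I,\chi_0)$-equivariant complexes on $\mathrm{Gr}$. Only the Iwahori orbits $C_\mu$ with $\mu\in\Lambda^\sharp$ carry nonzero ones. Write $j_{\mu!},\mathrm{IC}_\mu,j_{\mu*}$ for the extensions of the perverse rank one local system on $C_\mu$.

Let $E^*_\mu(A)$ and $E^!_\mu(A)$ be the graded multiplicity spaces of this local system in the $*$- and $!$-restrictions of $A$. Let $d(\mu)$ be the dimension of the corresponding orbit in $\mathrm{Gr}_H$.

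**Lemma 2** (Lusztig [Lu]; see also [DLYZ]). *The graded spaces $E^*_\nu(\mathrm{IC}_\mu)$ and $E^!_\nu(\mathrm{IC}_\mu)$ are the same as for the untwisted IC sheaves on $\mathrm{Gr}_H$.*

*Proof.* We recall Springer's argument. Work on the affine flag variety, and put
$$\operatorname{ch}A=\sum_{y,i}\dim H^{-\ell(y)-i}(A_y)\,v^iH_y$$
in the extended affine Hecke algebra of $H$, in Soergel's normalization. Call $A$ *parity* if $i+\ell^\sharp(y)$ has constant parity on the nonzero terms.

With $w,s$ as in Lemma 1, $\mathrm{IC}_r*A=R_{w^{-1}}(\mathrm{IC}_s*R_wA)$. The equivalences $R_w$ preserve normalized stalks, since they permute the standard objects. The usual computation on $\mathbb P^1$ therefore applies. If $A$ is parity, then $\mathrm{IC}_r*A$ is parity, with character $(H_r+v)\operatorname{ch}A$.

So for a reduced expression $y=r_1\cdots r_n\omega$, the complex $\mathrm{IC}_{r_1}*\dots*\mathrm{IC}_{r_n}*\mathrm{IC}_\omega$ has bar-invariant character. By the decomposition theorem and relative hard Lefschetz, it is the sum of $\mathrm{IC}_y$ and shifts of $\mathrm{IC}_z$ with $\ell^\sharp(z)<\ell^\sharp(y)$, with symmetric multiplicities. By induction, $\operatorname{ch}\mathrm{IC}_y$ is bar-invariant. The degree bounds for IC stalks then make it the Kazhdan–Lusztig basis element.

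Costalks follow by Verdier duality, which replaces $k$ by $-k$ and preserves $H$. Finally, descend along the $G/B$-bundle from the affine flag variety to $\mathrm{Gr}$. ∎

## 3. A criterion for the Hecke property

Call a $k$-twisted D-module $F$ on $Y\times X^\circ$ *exceptional* if
$$j_{r*}*F_I\cong F_I[1]\qquad\text{for all }r\in S^\sharp .$$
By Lemma 1 and (1), this says that $R_wF_I$ is a pull-back along $\pi_s$ for each of the corresponding pairs $(w,s)$. Pull-backs along $\pi_s$ are closed under subquotients, and $R_w$ is exact. So the condition passes to subquotients. It is also local on $X^\circ$.

**Proposition 3.** *Let $F$ be exceptional and $\omega\in\Omega$. Then $R_\omega F_I=(F^\omega)_I$ for an exceptional module $F^\omega$. For dominant $\lambda$ of class $\omega$,*
$$\mathrm{IC}^\lambda*F\cong F^\omega\otimes V^\lambda_\bullet,\qquad j^\lambda_**F\cong F^\omega\otimes H^\bullet(G/P_\lambda)[\langle2\rho_H,\lambda\rangle].$$

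No finiteness is assumed for $F$.

*Proof.* For a complex $A$ as in §2.4, the convolution $A*F$ lies in $D_{\chi_0}$. Put $F'=R_\omega F_I$.

**Step 1: cells.** Let $\mu$ have class $\omega$. The shortest element of $t^\mu W$ has the form $\omega r_1\cdots r_{d(\mu)}$, a reduced expression for $\ell^\sharp$. Its cell in the affine flag variety maps isomorphically to $C_\mu$. By Lemma 1,
$$j_{\mu*}*F\cong F'[d(\mu)]. \tag{3}$$

By Lemma 2, the fibre of $\mathrm{IC}_\mu\to j_{\mu*}$ is an iterated extension of objects $j_{\nu*}[-i]$. Here $i>0$, $d(\nu)<d(\mu)$, and $\nu$ has class $\omega$. By (3), the convolution of this fibre with $F$ lies in degrees $\ge2-d(\mu)$. Thus $\tau_{\le-d(\mu)}(\mathrm{IC}_\mu*F)$ maps isomorphically to $j_{\mu*}*F$. In particular,
$$\mathrm{IC}_\mu*F\to j_{\mu*}*F\quad\text{has a section.} \tag{4}$$

**Step 2: splitting.** Call $A$ *$!$-even* if each $E^!_\mu(A)$ lies in degrees congruent to $d(\mu)$ modulo $2$. Define *$*$-even* in the same way.

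The space $\operatorname{Hom}^\bullet(j_{\mu!},j_{\nu*})$ is zero for $\mu\ne\nu$. For $\mu=\nu$ it is the even ring $H^\bullet(B\widehat T)$. Hence even restrictions to a cell split into shifted local systems. Also, $\operatorname{Hom}(A_1,A_2[1])=0$ if $A_1$ is $*$-even and $A_2$ is $!$-even.

Suppose that $A$ is $!$-even up to a shift, and that its finitely many nonzero costalks all have class $\omega$. We claim that
$$A*F\cong F'\otimes\bigoplus_\mu E^!_\mu(A)[d(\mu)]. \tag{5}$$
We may assume that $A$ is $!$-even. Take a cell $C_\mu$ open in the support, and put $E=E^!_\mu(A)$. There is a triangle
$$A'\to A\to j_{\mu*}\otimes E,$$
where $A'$ is $!$-even and has the remaining costalks.

By Lemma 2, $\mathrm{IC}_\mu\otimes E$ is $*$-even. So its map to $j_{\mu*}\otimes E$ lifts to $A$. By (4), the triangle splits after convolution with $F$. Induction and (3) prove (5).

Both $\mathrm{IC}^\lambda$ and $j^\lambda_*$ have the same spaces $E^!_\mu$ as their counterparts on $\mathrm{Gr}_H$. For the first, this is Lemma 2. For the second, the costalks only record the codimensions of the Bruhat cells of $G/P_\lambda$, and these depend only on the Weyl group.

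So (5) applies to both, and the sum in (5) is the cohomology of the counterpart on $\mathrm{Gr}_H$. In the first case this is $V^\lambda_\bullet$, by geometric Satake [MV]. In the second it is $H^\bullet(G/P_\lambda)[\langle2\rho_H,\lambda\rangle]$.

**Step 3: descent.** Let $\pi:\mathcal Y/\mathcal I\to Y\times X^\circ$. By Step 2, $F'$ is a summand of a cohomology object of a pull-back. Hence $F'=\pi^*F^\omega$ for some $F^\omega$. This module is exceptional because $\omega$ normalizes $S^\sharp$.

It remains to descend an isomorphism $\phi:\pi^*C\to\pi^*C'$ of bounded complexes. The unit $\mathrm{id}\to\pi_*\pi^*$ has a natural retraction: multiply by a suitably normalized top power of the first Chern class of the relative anticanonical bundle, and integrate. Let $\phi'$ be the composite
$$C\to\pi_*\pi^*C\xrightarrow{\pi_*\phi}\pi_*\pi^*C'\to C'.$$
The operation $\phi\mapsto\phi'$ sends $\pi^*a$ to $a$, and it commutes with composition with pulled-back maps. Apply this to the truncation maps $\tau_{\le i}C\to C$ and $C'\to\tau_{\ge i}C'$. Since $\pi^*$ is fully faithful on the heart, we get $\pi^*H^i(\phi')=H^i(\phi)$. So $\phi'$ is an isomorphism. ∎

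Sections 2 and 3 apply equally to constructible sheaves with the perverse t-structure.

## 4. Proof of Theorem A

Let $N$ be a $\widetilde{\mathfrak g}$-module of level $k$, integrable for a congruence subgroup. Let $\mathcal L(N)$ be the sheaf on $\mathcal Y$ of coinvariants of $M\otimes N$ under
$$\mathfrak g_{\rm out}=\Gamma(X^\circ\setminus x,\mathfrak g_P).$$
It is a D-module, on which $\widetilde{\mathfrak g}$ acts by the Leibniz rule [BD, FBZ]. The functor $\mathcal L$ is right exact.

On simple highest weight modules $L(\xi)$, we let $\mathcal O\partial_t$ act by the Sugawara operators. So $\xi$ matters only modulo $\delta$. The sheaf $\Delta(M,N)$ is the descent of $\mathcal L(N)$ to $Y\times X^\circ$.

### 4.1. Inserting $L_k$

**Lemma 4.** *If $M_1$ is an $L_k$-module, then $\Delta(M,L_k)\cong\Delta(M)\boxtimes\mathcal O_{X^\circ}$.*

*Proof.* For $V_k$ in place of $L_k$, this is propagation of vacua [FBZ, AFW]. We must show that $J$ has zero image in $\Delta(M,V_k)$. We give the standard argument in families.

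Take a family of bundles over $\operatorname{Spec}R$, trivialized on the discs at the $z_i$. Let $C$ be its module of coinvariants. Then $\Delta(M,V_k)$ is $C\otimes\mathcal O(X^\circ)$. This embeds in $C(\!(x)\!)$ by expansion at $z_1$. Over the punctured disc at $z_1$, use the induced trivialization and the coordinate $t-x$ at the moving point.

We claim that the expansion of $[m\otimes v]$ is
$$\psi(m\otimes v)=[Y(v,x)^{(1)}m],$$
where the vertex operator acts on $M_1$. This holds when $v$ is the vacuum. So it suffices to check that $\psi$ is $\mathfrak g_{\rm out}$-invariant.

Let $a(t,x)$ be a section of $\mathfrak g_{\rm out}$. Write $a_<$, $a_>$ and $a_x$ for its expansions with coefficients in $R(\!(x)\!)(\!(t)\!)$, $R(\!(t)\!)(\!(x)\!)$ and $R(\!(x)\!)(\!(t-x)\!)$. The Borcherds identity says
$$a_>Y(v,x)=Y(v,x)a_<+Y(a_xv,x).$$
Therefore
$$\psi(a\cdot(m\otimes v))=\Big[\Big(a_>^{(1)}+\sum_{i\ne1}a^{(i)}\Big)Y(v,x)^{(1)}m\Big].$$
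This vanishes, because each coefficient of $a$ as a Laurent series in $x$ is a section of $\mathfrak g_P$ over $X^\circ$.

This proves the claim. The lemma follows, since $Y(v,x)$ kills $M_1$ for $v\in J$. ∎

### 4.2. Hecke modifications in families

The next lemma extends the insertion formula of [AFW] to any module at the Hecke point.

**Lemma 5.** *Let $S$ be a smooth affine variety and $g:S\to\widehat G$ a morphism. Pull $\mathcal L(N)$ back along $(u,y)\mapsto yg(u)$, and regard the result as a sheaf on $\mathcal Y$. It is $\mathcal L(\mathcal O(S)\otimes N)$, where $a\in\widetilde{\mathfrak g}$ acts on $\mathcal O(S)\otimes N$ by $\operatorname{Ad}(g^{-1})a$. A vector field $\partial$ on $S$ acts by $\partial+g^{-1}\partial g$.*

*Proof.* Regluing by $g$ changes neither $\mathfrak g_{\rm out}$ nor its expansions at the $z_i$. It changes the expansion at $x$ by $\operatorname{Ad}(g^{-1})$. This identifies the sheaves.

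The differential of $(u,y)\mapsto yg(u)$ sends the vector field $a$ to $\operatorname{Ad}(g^{-1})a$, and $\partial$ to $g^{-1}\partial g$. This identifies the actions. ∎

**Proposition 6.** *Let $\xi$ be a rational weight of level $k$, and $s$ a simple affine reflection.*

1. *If $\langle\xi,\alpha_s^\vee\rangle\in\mathbb Z_{\ge0}$, then $j_{s*}*\mathcal L(L(\xi))\cong\mathcal L(L(\xi))[1]$.*
2. *If $\langle\xi,\alpha_s^\vee\rangle\notin\mathbb Z$, then $j_{s*}*\mathcal L(L(\xi))\cong\mathcal L(L(s\cdot\xi))$.*

*Proof.* Put $N=L(\xi)$, and let $e,f$ be the Chevalley generators for $s$. The cell of $s$ is parametrized by $g(u)=\exp(ue)\dot s$, and $g^{-1}\partial_ug=-f$. By Lemma 5, the convolution, viewed on $\mathcal Y$, is obtained by applying $\mathcal L$ to
$$\mathbb C[u]\otimes N\xrightarrow{\ \partial_u-f\ }\mathbb C[u]\otimes N, \tag{6}$$
placed in degrees $-1$ and $0$. Here $a$ acts by $\exp(u\operatorname{ad}f)\operatorname{Ad}(\dot s^{-1})a$. As $\mathcal I$ is connected, an object of $D_\chi$ concentrated in one degree is determined by its underlying D-module on $\mathcal Y$.

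(1) The module $N$ is integrable for this $\mathfrak{sl}_2$. Conjugation by $\exp(uf)$ turns (6) into the de Rham complex of $\mathbb A^1$ tensored with the $\dot s$-twist of $N$. That twist is isomorphic to $N$.

(2) The convolution is t-exact by §2.2. So it equals $\mathcal L$ of the cokernel of (6).

The $\mathfrak{sl}_2$-weights of $N$ are nonintegral, and $e$ is locally nilpotent. Hence $N=\bigoplus_cN_c\otimes\mathsf M(c)$, where the $\mathsf M(c)$ are simple Verma modules for $\mathfrak{sl}_2$. In particular, $N$ is free over $\mathbb C[f]$. Let $N_f=N[f^{-1}]$. The map
$$u^j\otimes n\longmapsto j!\,f^{-j-1}n$$
identifies the cokernel with $N_f/N$, as one checks on $\mathbb C[f]$. The identity
$$b\,f^{-j-1}=\sum_{i\ge0}\binom{i+j}{i}f^{-i-j-1}(\operatorname{ad}f)^i(b)$$
shows that $a$ acts on $N_f/N$ by $\operatorname{Ad}(\dot s^{-1})a$. So the cokernel is Arkhipov's twist of $N$. If $v$ is the highest weight vector of $N$, then $f^{-1}v$ is a singular vector of weight $s(\xi+\alpha_s)=s\cdot\xi$.

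To prove simplicity, let $N\subsetneq N'\subset N_f$ be a submodule. The $\mathfrak{sl}_2$-modules $\mathsf M(c)_f/\mathsf M(c)$ are simple and pairwise nonisomorphic. So $N'$ contains $n\otimes\mathsf M(c)_f$ for some $c$ and some nonzero $n\in N_c$.

The space $\bigcap_jf^jN'$ is a $\widehat{\mathfrak g}$-submodule, because $\operatorname{ad}f$ is nilpotent. It is stable under $f^{-1}$ and meets $N$ nontrivially. Hence it equals $N_f$, and $N'=N_f$.

Thus the cokernel is $L(s\cdot\xi)$. Its $\mathcal O\partial_t$-action differs from the Sugawara action by a character. This character is zero, because $\mathcal O\partial_t$ is a perfect Lie algebra. ∎

### 4.3. Conclusion

Apply Proposition 6(2) along a reduced expression, and Lemma 5 for the length zero factor. For every minimal $w$ we get
$$R_w\mathcal L(L_k)\cong\mathcal L(L(w\cdot k\Lambda_0)). \tag{7}$$

Let $F=\Delta(M)\boxtimes\mathcal O_{X^\circ}$. By Lemma 4, $F_I=\mathcal L(L_k)$. Take $r,\beta,w,s$ as in Lemma 1. By (2) and admissibility,
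$$\langle w\cdot k\Lambda_0,\alpha_s^\vee\rangle=\langle k\Lambda_0+\widehat\rho,\beta^\vee\rangle-1\in\mathbb Z_{\ge0}.$$
Lemma 1, (7) and Proposition 6(1) now give $j_{r*}*F_I\cong F_I[1]$. So $F$ is exceptional.

By (7), $F^\omega=\Delta(M,L_\omega)$. Proposition 3 gives both formulas of Theorem A. If $\lambda\in Q^\sharp$ or $p=h_q$, then $L_\omega=L_k$, and the last assertion is Lemma 4. ∎

## 5. Proof of Theorem B

### 5.1. Singular support

We use two known theorems.

* For admissible $k$, the zero locus of the image of $J$ in $V_k/C_2(V_k)=\mathbb C[\mathfrak g]$ consists of nilpotent elements [A].
* The global nilpotent cone $\mathrm{Nilp}\subset T^*\mathrm{Bun}_G$ is isotropic [Gi; AGKRRV, Appendix D].

**Lemma 7.** *Let $k$ be admissible. Insert $L_k$ at $z$, and a finitely generated $(\widehat{\mathfrak g},G(\mathcal O))$-module at a fixed point $x\neq z$. The resulting D-module on $\mathrm{Bun}_G$ is coherent, with singular support in $\mathrm{Nilp}$. The same holds for $\Delta(L_k)$, and for its relative characteristic variety in a family of pointed curves.*

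*Proof.* For the PBW filtration, $\operatorname{gr}V_k$ is the ring of functions of $\varphi\in\mathfrak g[[t]]dt$. Let $c$ be a homogeneous invariant polynomial of positive degree. Some power $c^m$, of degree $D$ say, is the image of a vector $v\in J$ of conformal weight $D$.

Monomials of weight $D$ in $C_2(V_k)$ have PBW length less than $D$. So $v$ has symbol $c(\varphi(0))^m$. Applying the translation operator shows that all Taylor coefficients of $c(\varphi(t))^m$ lie in $\operatorname{gr}J$. Thus $\operatorname{gr}L_k$ is supported on nilpotent $\varphi$.

On any smooth chart, the PBW filtrations induce a good filtration on the coinvariants. The symbols of $\mathfrak g_{\rm out}$ cut out the global Higgs fields. A Higgs field in the characteristic variety is nilpotent on the disc at $z$, hence on all of $X$. The argument is unchanged over a base. ∎

This proves holonomicity.

### 5.2. Very general curves

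Call $(X,z)$ *good* if the vacuum vector does not lie in $\mathfrak g(X\setminus z)L_k$. For a good curve, the fibre of $\Delta(L_k)$ at the trivial bundle is nonzero. The projective line is good. For genus $g\ge1$ we use the sewing construction of [TUY, §6].

Take a stable one-pointed curve of genus $g$ with $3g-2$ nodes. Its normalization is a disjoint union of projective lines, each with three special points. Its universal deformation $\mathcal C$ over $R=\mathbb C[[\tau_1,\dots,\tau_{3g-2}]]$ is obtained by the plumbing $x_ey_e=\tau_e$.

A function on $\mathcal C\setminus z$ expands as a power series in the $\tau_e$. The coefficients are rational functions on the normalization, with poles only at the special points. At the two branches of the node $e$, the expansions are $\phi(x_e,\tau_e/x_e)$ and $\phi(\tau_e/y_e,y_e)$ for some $\phi\in R[[x_e,y_e]]$.

The module $L_k$ has finite-dimensional graded pieces. It has a nondegenerate form with $(a_nv,v')=-(v,a_{-n}v')$. Let $\varepsilon_d$ be the dual tensor in degree $d$, and put $\varepsilon(\tau)=\sum_d\tau^d\varepsilon_d$. Then
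$$(\tau^ja_{i-j}\otimes1+\tau^i\,1\otimes a_{j-i})\,\varepsilon(\tau)=0\qquad(i,j\ge0).$$
In other words, $a\otimes x^iy^j$ kills $\varepsilon(\tau)$.

By Lemma 4, each of the projective lines carries an invariant functional on $L_k^{\otimes3}$ with value $1$ on the vacua. Let $\psi$ be their product, and put
$$\Psi(v)=\psi\big(v\otimes\varepsilon(\tau_1)\otimes\dots\otimes\varepsilon(\tau_{3g-2})\big)\in R .$$
This functional is $\mathfrak g(\mathcal C\setminus z)$-invariant. Its value on the vacuum has constant term $1$. So the generic fibre of $\mathcal C$ is good.

This fibre lies over the generic point of $\mathcal M_{g,1}$. Bounding pole orders and degrees shows that the curves which are not good form a countable union of constructible subsets. None of these contains the generic point. Hence a very general pointed curve is good.

### 5.3. All curves

The coinvariants need not be $\mathcal O$-coherent, so ordinary semicontinuity does not apply. We specialize characteristic cycles instead.

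Given $(X,z)$, join it to a very general point of $\mathcal M_{g,1}$. This gives a family over a smooth connected affine curve $S$, with fibre $(X,z)$ at $s_0$ and all but countably many fibres good. After replacing $S$ by an étale neighbourhood of $s_0$, we can choose:

* a smooth affine chart $U\to S$ of the relative $\mathrm{Bun}_G$, of relative dimension $n$, on which the determinant line is trivial;
* a section $\sigma:S\to U$ lifting the trivial bundle;
* a function $u$ on $S$ with divisor $s_0$.

The coinvariants form a coherent $D_{U/S}$-module $\mathcal M$, whose formation commutes with base change. Let $\mathrm{Ch}\subset T^*(U/S)$ be the support of $\operatorname{gr}\mathcal M$. By Lemma 7, every fibre of $\mathrm{Ch}\to S$ has dimension at most $n$.

For good $s$, the point $\sigma(s)$ lies in the support of $\mathcal M_s$. By Bernstein's inequality, $\mathrm{Ch}_s$ then has an $n$-dimensional component through $(\sigma(s),0)$. There are infinitely many such $s$. So $\mathrm{Ch}$ has an irreducible component of dimension $n+1$ containing $\sigma(S)\times0$.

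Let $\eta$ be a generic point of the fibre of this component over $s_0$. By dimension, $\eta$ is also a generic point of $\mathrm{Ch}_{s_0}$. The module $(\operatorname{gr}\mathcal M)_\eta$ therefore has dimension one, and $u$ is a parameter for it. Its Hilbert–Samuel multiplicity is positive:
$$\operatorname{length}_\eta\operatorname{coker}(u\,|\operatorname{gr}\mathcal M)-\operatorname{length}_\eta\ker(u\,|\operatorname{gr}\mathcal M)>0 .$$

Consider the spectral sequence of the filtered complex $u:\mathcal M\to\mathcal M$. Its differentials are $\mathcal O_{T^*(U/S)}$-linear, and it stabilizes because the filtration is good. The difference of lengths above is therefore the same on every page from the first onwards. It follows that $\operatorname{gr}(\mathcal M/u\mathcal M)_\eta\ne0$.

Thus $\mathcal M_{s_0}\neq0$, and $\Delta(L_k)\ne0$ for $X$. ∎

## 6. Proof of Theorem C

Adding a multiple of $2h^\vee$ to $k$ changes neither the twisting nor the Hecke functors. So we may assume that $k$ is admissible.

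**Step 1: a simple exceptional sheaf.** By Lemma 4, $\Delta(L_k)$ is independent of the marked point. So §4.3 shows that $\Delta(L_k)\boxtimes\mathcal O_X$ is exceptional over all of $X$.

On holonomic modules, the de Rham functor is exact and faithful. It commutes with smooth pull-back, external product and proper push-forward, and it preserves singular support [HTT, Ch. 4; KS, Ch. XI]. Regularity is not needed for these statements. By (H2), the de Rham functor therefore commutes with each $R_w$.

By Theorem B, $\operatorname{DR}\Delta(L_k)$ is a nonzero twisted perverse sheaf. Choose a simple subquotient $A$, for instance the intermediate extension of a simple subquotient on a quasi-compact open substack. Then $F=A\boxtimes\mathbb C_X[1]$ is exceptional. Each $F^\omega$ is simple, since $R_\omega$ is an exact equivalence.

**Step 2: dependence on the point.** We show that
$$F^\omega\cong A_\omega\boxtimes E_\omega[1],$$
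where $A_\omega$ is simple with nilpotent singular support and $E_\omega$ is a rank one local system on $X$.

Convolution commutes with restriction to a point $x\in X$. Hence $F^\omega|_x[-1]$ is a simple perverse sheaf. By (7), it is a subquotient of $\operatorname{DR}\Delta(L_k,L_\omega)$, with $L_\omega$ inserted at $x$ and $L_k$ elsewhere. By Lemma 7, its singular support is nilpotent.

Work on a quasi-compact open substack $U$ of the determinant $\mathbb G_m$-torsor, chosen so that $F^\omega|_{U\times X}\ne0$. As $\mathrm{Nilp}$ is isotropic, $U$ has a finite stratification by smooth connected strata $U_a$ along which every complex with nilpotent singular support is locally constant [KS, Ch. VIII].

By generic topological triviality [V], there is a dense open $X'\subset X$ such that $F^\omega$ is locally constant on each $U_a\times X'$. Its support is irreducible and surjects onto $X$. So $F^\omega$ is the intermediate extension of an irreducible local system on some $U_a\times X'$.

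An irreducible local system on a product is an external product. Hence $F^\omega=A_\omega\boxtimes E'$, with both factors simple. Every $F^\omega|_x[-1]$ is simple, so every stalk of $E'[-1]$ is one-dimensional. This forces $E'=E_\omega[1]$ for a rank one local system $E_\omega$ on all of $X$.

**Step 3: the eigenvalue is central.** We have $(F^{\omega'})^\omega\cong F^{\omega\omega'}$. Apply Proposition 3 to $F^{\omega'}$. For $\lambda$ of class $\omega$, we get
$$\mathsf H^\lambda A_{\omega'}\cong\big(A_{\omega\omega'}\boxtimes(E_{\omega\omega'}\otimes E_{\omega'}^{-1})[1]\big)\otimes V^\lambda_\bullet. \tag{8}$$

Hecke functors at distinct points commute. Apply two of them, of classes $\omega$ and $\omega'$, to $A$ in both orders. Off the diagonal of $X^2$, this gives
$$(E_{\omega\omega'}\otimes E_{\omega'}^{-1})\boxtimes E_{\omega'}\cong E_\omega\boxtimes(E_{\omega\omega'}\otimes E_\omega^{-1}).$$
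Fixing the second point shows that $E_{\omega\omega'}\cong E_\omega\otimes E_{\omega'}$.

So $\omega\mapsto E_\omega$ is a class in $H^1(X,\Omega^*)$, where $\Omega^*=\operatorname{Hom}(\Omega,\mathbb C^\times)$. By (8), the sheaf $\Theta'=\bigoplus_{\omega'}A_{\omega'}$ satisfies
$$\mathsf H^\lambda\Theta'\cong(\Theta'\boxtimes E_\omega[1])\otimes V^\lambda_\bullet. \tag{9}$$

**Step 4: removing the central twist.** Let $Z$ be the centre of $G$ and $\mathcal Z$ a $Z$-torsor on $X$. For a weight $\nu$, let $\mathcal Z_\nu$ be the associated rank one local system. Twisting bundles by $\mathcal Z$ defines an automorphism $\gamma$ of $\mathrm{Bun}_G$ and of the Hecke stack. It does not change adjoint bundles, so it preserves all determinant lines.

Since $G$ is simply connected, $\lambda/q$ is a weight for every $\lambda\in\Lambda^\sharp$. By [FL, §2.1], the relative determinant line on the stratum of type $\lambda$ has the $2h^\vee q$-th root
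$$\vartheta^{(\lambda,\lambda)/q}\otimes\mathcal O(\lambda/q).$$
Here $\mathcal O(\lambda/q)$ is pulled back from the flag variety of $P_x$. The local system defining $\mathrm{IC}^\lambda$ is the Kummer local system of this root.

The automorphism $\gamma$ tensors this root with $\mathcal Z_{\pm\lambda/q}$. So it tensors $\mathrm{IC}^\lambda$ with $\mathcal Z_{\pm k\lambda}$. Consequently,
$$\mathsf H^\lambda(\gamma^*\Theta')\cong\gamma^*(\mathsf H^\lambda\Theta')\otimes\mathcal Z_{\epsilon k\lambda}, \tag{10}$$
where the sign $\epsilon$ depends only on conventions.

Let $Q$ be the root lattice and $Q^\vee\subset Q$ the coroot lattice. The homomorphism
$$\Omega\to X^*(T)/Q=\operatorname{Hom}(Z,\mathbb C^\times),\qquad\lambda\mapsto k\lambda,$$
is injective. Indeed, for $\lambda\in Q^\vee$, the condition $k\lambda\in Q$ means $\lambda\in qQ$. Comparing coefficients of simple roots gives $qQ\cap Q^\vee=Q^\sharp$.

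Therefore $Z\to\Omega^*$ is surjective. So is $H^1(X,Z)\to H^1(X,\Omega^*)$, because $H_1(X,\mathbb Z)$ is free. Choose $\mathcal Z$ such that $\mathcal Z_{\epsilon k\lambda}\cong E_\omega^{-1}$ for every $\omega$ and every $\lambda$ of class $\omega$. By (9) and (10), $\Theta=\gamma^*\Theta'$ has the required properties. ∎
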